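\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{com}{Comment}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\square$\par\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Di}{{\cal D}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\title{Herman rings and attracting periodic orbits\\ in spaces of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a rational function have $r$ non-repelling periodic orbits and $h$ cycles
of Herman rings. We prove that it is a limit of rational functions, of the
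same degree and ramification, with $r+2h$ attracting periodic orbits. Thus the
whole count of the Fatou-Shishikura inequality, with its weight two for rings,
is realized by an arbitrarily small perturbation, and maps for which it is an
equality are limits of hyperbolic maps. We also show that rotation numbers of
rings and multipliers of non-repelling orbits vary independently, and that
maps with $h$ cycles of rings form a set of real codimension exactly $h$. No
assumption is made on the rotation numbers or on the critical orbits.
\end{abstract}

\section{Introduction}

Every attracting periodic orbit of a rational function attracts a critical
value. Fatou proposed to count the other non-repelling orbits by perturbing
them into attracting ones, and Shishikura~\cite{Sh} showed that this can be
done for all of them at once. Epstein~\cite{Ep} obtained the resulting bound
by means of quadratic differentials. Levin~\cite{Le} proved that the
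multipliers of such orbits are local coordinates, so that they can be moved
independently.

Herman rings have remained outside this picture. A cycle of rings has weight
two in Shishikura's inequality, but the weight comes from a surgery which cuts
the sphere along the rings, and the maps it produces are not close to the
given one. For nearby maps there is Ma\~n\'e's theorem~\cite{Ma} that a map
with a ring is unstable, which accounts for one new attracting orbit.

Our main result is that every cycle of rings unfolds into two attracting
orbits, and that all rings and all indifferent orbits can be unfolded
together. Let $f$ be a rational function of degree $d\ge2$ with $q$ different
critical values. Denote by $\Lambda$ the space of rational functions of degree
$d$ which have the same multiplicities of critical points as $f$ and have $q$
different critical values.

\begin{theo}\label{main}
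Suppose that $f$ has $r$ non-repelling periodic orbits and $h$ cycles of
Herman rings. Then every neighborhood of $f$ in $\Lambda$ contains a map with
at least $r+2h$ attracting periodic orbits.
\end{theo}

\begin{coro}\label{hyp}
We have $r+2h\le q$. If $f$ has $r_0$ indifferent orbits, and exactly $r_0+2h$
of its critical values lie outside the attracting basins, then $f$ is a limit
of hyperbolic maps. In particular, this is so if $r+2h=q$.
\end{coro}

Indeed, a critical value in an attracting basin stays there under a small
perturbation, so the new attracting orbits attract all remaining critical
values. For example, every map $\lambda z^2(az+1)/(z+a)$ with a Herman ring is
a limit of hyperbolic cubic maps with four attracting orbits.

The first step is to extend to rings Levin's connection between the dynamical
plane and the parameter space. It shows that rotation numbers and multipliers
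are independent (Theorem~\ref{indep}). As a consequence they can be prescribed
(Proposition~\ref{coord}), and the size of the set of maps with rings can be
determined (Theorem~\ref{dim}).

The two orbits are then found as follows. We give one ring a {\it complex}
rotation number, lying just above a rational number. An iterate of the new map
pushes the former ring slowly from one side to the other along a large number
of thin tubes. Every tube on which this slow motion breaks down uses up a
definite area, in a metric defined by the critical values, and there is not
enough area for all of them. A surviving tube ends at a non-repelling orbit
(Proposition~\ref{sink}). Next we twist the ring while keeping the complex
rotation number fixed. The Julia set now runs across the ring and cannot
follow the twist, which forces a second orbit to appear
(Proposition~\ref{twist}).

\begin{com}
The proof of Theorem~\ref{indep} uses Thurston's contraction principle in the
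way of~\cite{Ep} and~\cite{Le}; for periodic orbits alone the argument is
theirs. A treatment of Herman rings by quadratic differentials is announced
in~\cite{Ep}; we have not seen it. Persistence of invariant annuli in families
{\it assumed} to be transversal goes back to Arnold~\cite{Ar} and
Risler~\cite{Ri}, who also consider complex rotation numbers; see
also~\cite{GY}, and~\cite{BFGH} for the cubic family above. The passage from
an arbitrary irrational rotation number to nearby Diophantine ones is similar
to~\cite{Ts}. Bounding a sum of Schwarzian derivatives by the area of disjoint
sets is a familiar device. Ye~\cite{Ye} uses an area bounded by the number of
critical values in a different way, to exclude wandering domains.
\end{com}

\begin{com}
We do not prove that the two orbits born from a ring can be made indifferent
at the same time, which would place $f$ in the support of the second
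bifurcation current (see~\cite{Du}). Nor do we obtain extra orbits from
critical points captured by rotation domains or from multiple parabolic
petals.
\end{com}

Sect.~\ref{form} contains the remaining statements. In Sect.~\ref{red} we
deduce Theorem~\ref{main} from three propositions, and
Sects.~\ref{pindep}--\ref{ptwist} contain the proofs. We use freely the basic
theory of Fatou and Julia sets~\cite{Mi}. We write
$$\Pi_a=\{\zeta\in\C/\Z:|\im\zeta|<a\},$$
and $\|\cdot\|_a$ is the supremum norm on $\Pi_a$. The pullback of a vector
field $\xi$ is $f^*\xi=(\xi\circ f)/f'$. The letters $c,C$ denote positive
constants which may change from line to line.

\section{Rotation numbers as coordinates. Formulation of results}\label{form}

\subsection{The space $\Lambda$}

By~\cite{Le}, $\Lambda$ is a complex manifold of dimension $q+3$. (There a
fixed point is placed at infinity, which lowers the dimension by one.) We
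record the tangent vector of a curve $f_\lambda$ through $f$ by the rational
vector field $\eta=\dot f/f'$. Then
\begin{equation}\label{iter}
\frac{d}{d\lambda}f^p_\lambda=(f^p)'\,\eta_p,\qquad\mbox{where}\quad
\eta_p=\sum_{k=0}^{p-1}(f^k)^*\eta .
\end{equation}

\begin{lem}\label{tangent}
Let $\xi$ be a vector field holomorphic near the critical values of $f$. Let
$\eta$ be a rational vector field which is holomorphic away from the critical
points, and such that $\eta-f^*\xi$ is holomorphic at each of them. Then
$\eta$ is tangent to $\Lambda$.
\end{lem}

\begin{proof}
As in~\cite{Le}, take diffeomorphisms $\phi_\lambda$ of the sphere, depending
holomorphically on $\lambda$, with $\phi_0=\id$, which near the critical
values are conformal and satisfy $\dot\phi=\xi$. Take quasiconformal maps
$\psi_\lambda$, holomorphic in $\lambda$ and with $\psi_0=\id$, such that
$\phi_\lambda\circ f\circ\psi_\lambda^{-1}$ is rational. This curve lies in
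$\Lambda$. Its tangent vector $f^*\dot\phi-\dot\psi$ has the same polar parts
as $\eta$. The difference is a holomorphic vector field on the sphere, and is
removed by composing $\psi_\lambda$ with M\"obius maps.
\end{proof}

\subsection{Independence}

We attach to each periodic orbit and to each cycle of rings a compact set $K$
with $f(K)=K$, and a linear functional $\ell$ on vector fields holomorphic
near $K$. The coordinate is chosen so that $\infty\notin K$.

\paragraph{Periodic orbits.}
Let $K$ be the orbit of a point $b$ of exact period $p$ and multiplier
$\rho\ne0$. For $g$ near $f$, let $\chi(g)$ be the increment of the multiplier
if $\rho\ne1$, and let $\chi(g)=g^p(b)-b$ if $\rho=1$. By~(\ref{iter}), the
differential of $\chi$ at $f$ is
$$\ell(\eta)=\rho\,\eta_p'(b)+\frac{(f^p)''(b)}{1-\rho}\,\eta_p(b)\quad(\rho\ne1),
\qquad \ell(\eta)=\eta_p(b)\quad(\rho=1).$$

\paragraph{Herman rings.}
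Let $A$ be a ring of period $p$. There is a conformal isomorphism
$\Psi:\Pi_W\to A$ with $f^p(\Psi(\zeta))=\Psi(\zeta+\alpha)$, where $\alpha$
is irrational. Let $K$ be the union of the {\it circles} $f^k(\Psi(\R/\Z))$,
$0\le k<p$, and set
$$\ell(\eta)=\int_0^1(\Psi^*\eta_p)(s)\,ds .$$
This is the first variation of the rotation number.

\medskip
In all cases the functional is invariant:
\begin{equation}\label{inv}
\ell(f^*\xi)=\ell(\xi).
\end{equation}
To check this, note that $\eta=f^*\xi-\xi$ gives $\eta_p=(f^p)^*\xi-\xi$, and
substitute.

\begin{theo}\label{indep}
The functionals of any finite collection of different cycles of Herman rings
and different non-repelling orbits with non-zero multipliers are linearly
independent on the tangent space of $\Lambda$ at $f$.
\end{theo}

\subsection{Prescribing multipliers and rotation numbers}

Mark $r\ge0$ such orbits, with functions $\chi_j$, and $h\ge0$ cycles of
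rings, with data $p_i,W_i,\Psi_i,\alpha_i$. By Theorem~\ref{indep} there is a
chart
$$x=(u,y)\in\C^{r+h}\times\C^{q+3-r-h}$$
of $\Lambda$, centered at $f$, in which the differentials at $f$ of the
components of $u$ are the marked functionals. Put
$$\Di_\gamma=\{\sigma\in\C:\ |\sigma-l/k|\ge\gamma k^{-4}
\mbox{ for all integers $l$ and $k\ge1$}\}.$$

\begin{prop}\label{coord}
Let $\delta>0$ be small enough and $\gamma=\delta/20$. Suppose that
$$|w_j|\le\delta,\qquad |\sigma_i-\alpha_i|\le\delta,\qquad
\sigma_i\in\Di_\gamma,\qquad |y|\le\delta .$$

1. There is a map $g=(u,y)$ with $u=(w,\sigma-\alpha)+o(\delta)$ and
$\chi_j(g)=w_j$, and there are univalent maps $\Phi_i$ of annuli $\Pi_{b_i}$,
such that
\begin{equation}\label{conj}
g^{p_i}(\Phi_i(\zeta))=\Phi_i(\zeta+\sigma_i)
\end{equation}
whenever both sides are defined. As $\delta\to0$, we have $b_i\to W_i$ and
$\Phi_i\to\Psi_i$ locally uniformly. The convergence is uniform in
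$w,\sigma,y$.

2. Let $r=0$. Let $f_t$, $f_0=f$, be a holomorphic family in $\Lambda$ in
which the marked rings persist with the same rotation numbers. Suppose that
their uniformizations $\Psi_{i,t}$ are holomorphic in $(t,\zeta)$ and defined
on $\Pi_{W_i(t)}$, with $W_i(t)$ continuous. Fix a small enough $t_0>0$. Then
for small $\delta$ there are $g_t\in\Lambda$ and $\Phi_{i,t}$, holomorphic in
$|t|<t_0$, which satisfy~(\ref{conj}) with $\sigma_i$ independent of $t$. As
$\delta\to0$, we have $g_t\to f_t$ and $\Phi_{i,t}\to\Psi_{i,t}$, uniformly for
$|t|<t_0$ and $|\im\zeta|\le\theta W_i(t)$, for every $\theta<1$.
\end{prop}

If $\sigma_i$ is real, (\ref{conj}) shows that $\Phi_i(\R/\Z)$ is an invariant
circle of a rotation domain of $g$. Each side of a marked circle of $f$
contains a repelling periodic point, and so does the annulus between any two
marked circles. These points persist. Hence, for small $\delta$, {\it the
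indices $i$ with real $\sigma_i$ give different cycles of Herman rings of $g$}.
The same holds for $g_t$.

The next lemma supplies the numbers $\sigma_i$.

\begin{lem}\label{dioph}
Let $0<\delta\le1$ and $\gamma=\delta/20$.

(a) Every real interval of length $\delta$ meets $\Di_{2\gamma}$ in a set of
positive length.

(b) If $\beta\in\Di_{2\gamma}$ is real and $j/m$ is a convergent of its
continued fraction, then $j/m+i\gamma m^{-4}\in\Di_\gamma$.
\end{lem}

\begin{proof}
(a) The excluded length is at most $\sum_k(k+2)\,4\gamma k^{-4}<14\gamma<\delta$.

(b) For $k\ge m$ the imaginary part gives the required bound. For $k<m$ we
have $|j/m-l/k|>m^{-2}>|\beta-j/m|$, and so
$2|j/m-l/k|\ge|\beta-l/k|\ge2\gamma k^{-4}$.
\end{proof}

\begin{theo}\label{dim}
Let $h\ge1$, let ${\cal H}_h\subset\Lambda$ be the set of maps with at least
$h$ cycles of Herman rings, and let $N=\dim_{\R}\Lambda-h$. Then ${\cal H}_h$
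is covered by countably many Lipschitz graphs of real dimension $N$. It has
positive $N$-dimensional Hausdorff measure in every neighborhood of each of
its points.
\end{theo}

The same statement, with the same proof, holds in the space of all rational
functions of degree $d$.

\section{Theorem~\ref{main}: reductions}\label{red}

\paragraph{Indifferent orbits.}
\begin{lem}\label{attr}
A map with $r$ non-repelling orbits and $h$ cycles of rings is a limit in
$\Lambda$ of maps with at least $r$ attracting orbits and $h$ cycles of rings.
\end{lem}

\begin{proof}
Attracting orbits persist. Mark the indifferent orbits and the rings, and
apply Proposition~\ref{coord} with real $\sigma_i$ and $y=0$. For an orbit
with $\rho\ne1$ take $w=-\delta\rho$; the new multiplier is $(1-\delta)\rho$.

If $\rho=1$, write $f^p(b+z)=b+z+az^{k+1}+\dots$ with $a\ne0$. Choose $z_0$
with $az_0^k<0$ and $|az_0^{k+1}|=\delta$, and take $w=-az_0^{k+1}$. Then
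$$g^p(b+z)-b-z=a(z^{k+1}-z_0^{k+1})+O(\delta|z|+|z|^{k+2}).$$
So $g^p$ has a fixed point $b+z_0(1+o(1))$. Since $\delta=o(|z_0|^k)$, its
multiplier is $1+(k+1)az_0^k(1+o(1))$, and it is attracting.
\end{proof}

\paragraph{The first orbit.}
\begin{prop}\label{sink}
Fix a compact set of rational functions of degree $d$, and a compact family of
univalent maps of an annulus $\Pi_b$ into the sphere. There is $c_*>0$ with
the following property. Let $g$ and $\Phi$ belong to these sets, and let
$$g^n(\Phi(\zeta))=\Phi(\zeta+i\eps),\qquad 0<\eps\le c_*/n^2,$$
whenever both sides are defined. Then $g^n$ has an attracting or parabolic
fixed point whose multiplier has modulus at least $1/2$.
\end{prop}

\paragraph{The second orbit.}
We use the standard quasiconformal deformation of a ring~\cite{MS}. Let $A$ be
a ring of $f$ with data $p,W,\Psi,\alpha$. For $|t|<1/2$ the map
$L_t(\zeta)=\zeta+t\im\zeta$ commutes with real translations, and its complex
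dilatation is the constant $-t/(2i+t)$. Transfer this dilatation to $A$ by
$\Psi$, spread it over the grand orbit of $A$ by $f$, and extend it by zero.
Let $\phi_t$ be the normalized solution of the Beltrami equation. We call
$$f_t=\phi_t\circ f\circ\phi_t^{-1}$$
the {\it twist family}. It is a holomorphic family in $\Lambda$.

The ring $\phi_t(A)$ has rotation number $\alpha$ and is uniformized by
$$\Psi_t=\phi_t\circ\Psi\circ L_t^{-1}\quad\mbox{on }\Pi_{W(t)},\qquad
W(t)=(1+\im t)W .$$
Differentiating $\Psi_t\circ L_t=\phi_t\circ\Psi$ with respect to $\bar t$, we
see that $\Psi_t$ is holomorphic in $t$. On the other cycles of rings $\phi_t$
is conformal. So the second part of Proposition~\ref{coord} applies to $f_t$.

\begin{prop}\label{twist}
Let $g_{k,t}$, $|t|<t_0$, be holomorphic families which converge to the twist
family as $k\to\infty$. Suppose that
$$g_{k,t}^p(\Phi_{k,t}(\zeta))=\Phi_{k,t}(\zeta+\sigma_k),\qquad
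\im\sigma_k>0,\qquad\sigma_k\to\alpha,$$
where $\Phi_{k,t}\to\Psi_t$ as in Proposition~\ref{coord}. Then for every
large $k$ there is $t$ such that $g_{k,t}$ has an irrationally indifferent
periodic orbit.
\end{prop}

\paragraph{Concluding argument.}
We prove Theorem~\ref{main} by induction on $h$. For $h=0$ it is
Lemma~\ref{attr}. Let $h\ge1$, and let $\cal U$ be an open neighborhood of $f$
in $\Lambda$. By Lemma~\ref{attr} we may assume that the $r$ orbits are
attracting. Let $f_t$ be the twist family of the first ring. Take $t_0$ small,
so that in particular $f_t\in\cal U$ for $|t|\le t_0$.

Let $\delta=1/k$ and $\gamma=\delta/20$. By Lemma~\ref{dioph} there are real
$\beta_i\in\Di_{2\gamma}$ with $|\beta_i-\alpha_i|\le\delta/2$. Put
$$\sigma_1=j/m+i\gamma m^{-4},\qquad \sigma_i=\beta_i\quad(i\ge2),$$
where $j/m$ is a convergent of $\beta_1$, with $m\ge k$ so large that
$|\sigma_1-\alpha_1|\le\delta$. For large $k$, Proposition~\ref{coord} gives a
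family $g_{k,t}$ in $\cal U$. All its maps have $h-1$ cycles of Herman rings.
They also have $r$ attracting orbits, whose periods are fixed and whose
multipliers stay uniformly inside the unit disk.

By Proposition~\ref{twist}, one of these maps $g$ has an irrationally
indifferent orbit. Put $n=p_1m$. Iterating~(\ref{conj}) $m$ times, we get
$$g^n(\Phi_{1,t}(\zeta))=\Phi_{1,t}(\zeta+i\eps),\qquad
\eps=\gamma m^{-3}=o(n^{-2}).$$
Proposition~\ref{sink}, applied on $\Pi_{W_1/4}$, gives an attracting or
parabolic orbit of $g$. It is not one of the $r$ old orbits, because a fixed
point of $g^n$ on one of those has multiplier tending to zero as $k\to\infty$.

Thus $g\in\cal U$ has $r+2$ non-repelling orbits and $h-1$ cycles of rings. By
induction, $\cal U$ contains a map with $r+2+2(h-1)$ attracting orbits.
\hfill$\square$

\section{Proof of Theorem~\ref{indep}}\label{pindep}

\paragraph{The identity.}
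Let $\ell$ be a linear combination of some of the functionals, with all
coefficients non-zero. Let $K$ be the union of the corresponding compact sets.
Put
$$\xi_z(w)=\frac1{z-w},\qquad B(z)=\ell(\xi_z),\qquad
TB(z)=\sum_{f(w)=z}\frac{B(w)}{f'(w)^2}.$$
The function $B$ is holomorphic off $K$. On the periodic orbits it has poles
of order at most two. At a marked point $b$ the order is exactly two if
$\rho\ne1$, and exactly one if $\rho=1$.

Near each circle, $B$ is a Cauchy integral with analytic density plus a
holomorphic function, so it is bounded there. On $\Psi(\R/\Z)$ the density is a
non-zero multiple of $((\Psi^{-1})')^2$, so $B$ has a non-zero jump across
this circle.

For $z\notin K$ outside a finite set, consider the vector field
$$\eta^z=f^*\xi_z-\sum_{f(w)=z}\frac{\xi_w}{f'(w)^2}.$$
Its poles at the preimages of $z$ cancel. So it is tangent to $\Lambda$ by
Lemma~\ref{tangent}. By~(\ref{inv}),
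\begin{equation}\label{ident}
B(z)-TB(z)=\ell(\eta^z).
\end{equation}
The vector $\eta^z$ moves each finite critical value $v$ with velocity
$1/(z-v)$. Thus~(\ref{ident}) is the identity of~\cite{Le}, with rotation
numbers allowed in place of multipliers.

\paragraph{Contraction.}
Assume that $\ell$ vanishes on the tangent space. Then $TB=B$. Moreover,
$\ell$ vanishes on the vector fields $1,w,w^2$, so $B(z)=O(z^{-4})$ at
infinity. By the triangle inequality,
$$\Delta(z):=\sum_{f(w)=z}\frac{|B(w)|}{|f'(w)|^2}-|B(z)|\ge0 .$$
Let $U_\eps$ be the union, over the periodic orbits in $K$, of the sets
$f^k(\{|z-b|<\eps\})$, $0\le k<p$. Integrating with respect to area and
changing variables, we get
$$\int_{\C\setminus U_\eps}\Delta
=\int_{\C\setminus f^{-1}(U_\eps)}|B|-\int_{\C\setminus U_\eps}|B|
\le\int_{U_\eps\setminus f^{-1}(U_\eps)}|B| .$$
Since $|\rho|\le1$, the last set is covered by the images under $f^{p-1}$ of
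the annuli $\eps-C\eps^2\le|z-b|<\eps$. So the last integral is $O(\eps)$.
Hence $\Delta=0$ almost everywhere, and for every measurable set $E$
\begin{equation}\label{mass}
\int_{f^{-1}(E)}|B|=\int_E|B| .
\end{equation}

Suppose that a ring occurs in $\ell$. Let $E$ be the union of the closures of
$f^k(\Psi(\Pi_{W/2}))$, $0\le k<p$. Then $f(E)=E$ and $\int_E|B|<\infty$.
By~(\ref{mass}), $B=0$ almost everywhere on $f^{-n}(E)\setminus E$ for every
$n$.

Each component $\Omega$ of the complement of $K$ contains one half of some
ring, together with all but finitely many points of the adjacent boundary
component of that ring. So $\Omega$ contains a disk which is centered on the
Julia set and is disjoint from $E$. An iterate of this disk meets the interior
of $E$. Therefore $B$ vanishes on an open subset of $\Omega$, and hence on
$\Omega$. This contradicts the jump of $B$.

Suppose that no ring occurs. We finish as in~\cite{Ep},~\cite{Le}. Now $B$ is
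a non-zero rational function. Since $\Delta=0$, the rational function
$(B\circ f)(f')^2/B$ is positive almost everywhere. So it is constant, and
$TB=B$ shows that the constant is $d$. Then $(B\circ f^p)((f^p)')^2/B=d^p$. But
at the pole $b$ the left side equals $1$, both for a double pole and for a
simple pole with $\rho=1$. This contradiction proves the theorem.
\hfill$\square$

\section{Proofs of Proposition~\ref{coord} and Theorem~\ref{dim}}

\subsection{Linearization}

We need Arnold's theorem with a smallness condition which is linear in
$\gamma$, and we recall its proof.

\begin{lem}\label{kam}
Let $0<b<a$. There are $c,C>0$, depending only on a lower bound for $a-b$, as
follows. Let $0<\gamma<1$, $\sigma\in\Di_\gamma$, $|\im\sigma|<b$, and let $P$
be holomorphic on $\Pi_a$ with $\|P\|_a\le c\gamma$. Then there are
$\lambda\in\C$ and a function $k$, holomorphic on $\Pi_b\cup(\Pi_b+\sigma)$,
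such that
$$k(\zeta+\sigma)-k(\zeta)=P(\zeta+k(\zeta))-\lambda\quad\mbox{on }\Pi_b,$$
$$|k|\le C\|P\|_a/\gamma,\qquad
\Big|\lambda-\int_0^1P\Big|\le C\|P\|_a^2/\gamma .$$
They depend holomorphically on $P$ and do not depend on the choice of $a,b$.
\end{lem}

\begin{proof}
For integers $l\ne0$, both $1/(e^{2\pi il\sigma}-1)$ and
$e^{2\pi il\sigma}/(e^{2\pi il\sigma}-1)$ are $O(|l|^3/\gamma)$. So for $F$ of
mean zero on $\Pi_s$, the equation $Y(\cdot+\sigma)-Y=F$ has a unique solution
of mean zero. Both $Y$ and $Y(\cdot+\sigma)$ are bounded on $\Pi_{s-\vartheta}$
by $C\gamma^{-1}\vartheta^{-4}\|F\|_s$.

Given an approximate solution $(k,\lambda)$ on $\Pi_s$, put $U=\id+k$ and
$$E=P\circ U-\lambda-k(\cdot+\sigma)+k .$$
Then $E'=(1+P'\circ U)U'-U'(\cdot+\sigma)$. Solve
$$Y(\cdot+\sigma)-Y=(E-\lambda_1)/U'(\cdot+\sigma),$$
where the constant $\lambda_1$ makes the mean of the right side zero. Replace
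$(k,\lambda)$ by $(k+U'Y,\lambda+\lambda_1)$. The new error is
$E'Y+O(\gamma|Y|^2)$, because $P''=O(\gamma)$ on smaller annuli. So, as long as
$k$, $k'$ and their translates by $\sigma$ remain small,
$$\|E_{\rm new}\|_{s-2\vartheta}/\gamma\le
C\vartheta^{-8}\,(\|E\|_s/\gamma)^2 .$$
On $\Pi_{s-2\vartheta}$ these four functions change by at most
$C\vartheta^{-5}\|E\|_s/\gamma$.

Start from $k=0$, $\lambda=0$, $s=(a+b)/2$, and use
$\vartheta=2^{-n-3}\min(a-b,1)$ at step $n\ge0$. For small $c$ the iteration
converges and gives the bound for $k$. Integrating the equation gives
$\lambda=\int_0^1P\circ U$, and the bound for $\lambda$ follows. Every step is
holomorphic in $P$ and makes no reference to $a,b$.
\end{proof}

\subsection{Proof of Proposition~\ref{coord}}

Consider one ring, and let $u_i$ be its coordinate. Fix $b<a<W$ and a small
$\eps>0$. Let $g$ have coordinate $x=O(\delta)$, and let $\eta$ be the tangent
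vector $x$. By~(\ref{iter}), on a neighborhood of $\overline{\Pi_a}$,
$$\Psi^{-1}\circ g^p\circ\Psi=\id+\alpha+\Psi^*\eta_p+O(\delta^2).$$
The function $\Psi^*\eta_p$ is linear in $x$ and has mean $u_i$. Truncate its
Fourier series at an order depending on $\eps$. Since $\alpha$ is irrational,
we find a trigonometric polynomial $Q_x$, linear in $x$, with
$$\|\Psi^*\eta_p-u_i-Q_x(\cdot+\alpha)+Q_x\|_a\le\eps|x| .$$
If $\delta$ is small in terms of $\eps$, conjugation by $\id+Q_x$ turns our map
into $\id+\alpha+u_i+O(\eps\delta)$ on $\Pi_a$.

Now write $u=(w,\sigma-\alpha)+v$ with $|v|<\sqrt\eps\,\delta$. The map becomes
$\id+\sigma_i+P_i$ with $P_i=v_i+O(\eps\delta)$. So
$\|P_i\|_a/\gamma=O(\sqrt\eps)$, and Lemma~\ref{kam} applies. It gives
$k_i=O(\sqrt\eps)$ and $\lambda_i=v_i+O(\eps\delta)$. For the periodic orbits,
$\chi_j(g)-w_j=v_j+O(\delta^2)$.

Thus $v\mapsto v-(\chi-w,\lambda)$ maps the ball of radius $\sqrt\eps\,\delta$
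holomorphically into the ball of radius $C\eps\delta$. By Cauchy's estimates it
has a unique fixed point. At this point $\chi=w$ and $\lambda=0$, so
(\ref{conj}) holds with
$$\Phi_i=\Psi_i\circ(\id+Q_x)\circ(\id+k_i).$$
On a slightly smaller annulus this map is univalent and $O(\sqrt\eps)$-close to
$\Psi_i$. Letting $b\to W_i$ and $\eps\to0$ slowly enough as $\delta\to0$, we
get the first part.

For the second part write $g=f_t+x$ in the chart, with $x$ in the subspace
$y=0$. The functionals of the rings of $f_t$ are holomorphic in $t$. For
$|t|\le t_0$ they remain linear coordinates on this subspace, and we use them
as $u$. Take for $a$ and $b$ fixed fractions of $W_i(t)$, and use the same
order of truncation for all $t$. Then all estimates are uniform in $t$, and all
objects, including the fixed point $v$, are holomorphic in $t$.
\hfill$\square$

\subsection{Proof of Theorem~\ref{dim}}

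Fix periods $p_1,\dots,p_h$ and a rational number $b>0$. A {\it marked map} is
a map $g\in\Lambda$ together with the restrictions $\Phi_i$ to $\Pi_b$ of
uniformizations of $h$ rings, which have these periods and lie in different
cycles. With locally uniform convergence, marked maps form a separable metric
space. Every map of ${\cal H}_h$ appears in one of these countably many spaces.

Let two marked maps $g,\tilde g$ tend to a marked map $f$, and use the chart
$(u,y)$ at $f$ with $r=0$. We claim that their rotation numbers satisfy
\begin{equation}\label{lip}
\alpha_i(\tilde g)-\alpha_i(g)=u_i(\tilde g)-u_i(g)+o(|\tilde g-g|).
\end{equation}
Indeed, let $\eta$ be the tangent vector $\tilde g-g$ at $f$. On $\Pi_{b/2}$,
$$\Phi_i^{-1}\circ\tilde g^{p_i}\circ\Phi_i=\id+\alpha_i(g)+P,\qquad
P=\Psi_i^*\eta_{p_i}+o(|\tilde g-g|).$$
The map $U=\Phi_i^{-1}\circ\tilde\Phi_i$ tends to the identity, and
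$$U(s+\alpha_i(\tilde g))=U(s)+\alpha_i(g)+P(U(s)).$$
Integration over $0\le s\le1$ gives~(\ref{lip}).

The left side of~(\ref{lip}) is real. So the maps in a small marked
neighborhood of $f$ lie on a Lipschitz graph over the $N$ real variables
$(\re u,y)$. By separability, countably many such graphs cover ${\cal H}_h$.

By~(\ref{lip}) again, $g\mapsto(\alpha(g),y)$ is a well defined Lipschitz
function on the maps of this neighborhood. By Proposition~\ref{coord} and
Lemma~\ref{dioph}(a), its image has positive measure in $\R^N$. This gives the
lower bound. \hfill$\square$

\section{Proof of Proposition~\ref{sink}}\label{psink}

In this section distances, disks $D(z,R)$, area, and norms of derivatives on
the sphere refer to the metric $2|dz|/(1+|z|^2)$. Constants depend only on the
two compact families. We write $G=g^n$, and $S$ is the Schwarzian derivative.

\paragraph{The scale of univalence.}
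Let $V$ be the set of critical values of $G$. It has at most $(2d-2)n$ points.
Let $L\ge2$ be a common Lipschitz constant of the maps $g$, and put
$$\omega(z)=\max\{\dist(z,V),\,L^{-2n}\}.$$
This function is $1$-Lipschitz and is at most $\pi$. Each point of $V$
contributes at most $Cn$ to the integral of $\omega^{-2}$, so
\begin{equation}\label{area}
\int\omega^{-2}\le Cn^2 .
\end{equation}

\begin{lem}\label{univ}
There is $c_0>0$ as follows. If $1/2\le\|G'(w)\|\le2$ and $z=G(w)$, then $G$ is
injective on $D(w,c_0\omega(z))$, and on this disk
$$\big\|\nabla\log\|G'\|\big\|\le C/\omega(z),\qquad \|SG\|\le C/\omega(z)^2 .$$
\end{lem}

\begin{proof}
By the Koebe distortion theorem it suffices to show that $G$ maps a disk
$D(w,c\,\omega(z))$ univalently into the hemisphere centered at $z$.

Let $\omega(z)=\dist(z,V)$. The branch of $G^{-1}$ taking $z$ to $w$ is
univalent on $D(z,\omega(z))$ and omits the critical points of $g$. The
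critical set of $g$ has diameter at least $c$, by compactness, so the branch
omits a point at a definite distance from $w$. By the Koebe one-quarter
theorem, the image of $D(z,\omega(z)/2)$ contains $D(w,c\,\omega(z))$.

Let $\omega(z)=L^{-2n}$. The map $G$ sends $D(w,L^{-n})$ into $D(z,1)$. After
rotating $w$ and $z$ to the origin, Cauchy's estimate gives $|G''|\le CL^{2n}$
on half of this disk. So $G$ is univalent on $D(w,cL^{-2n})$.
\end{proof}

\paragraph{Tubes.}
For integers $0\le j<\lfloor1/\eps\rfloor$ and $m\ge0$, put
$$\psi_{j,m}(\tau)=G^m(\Phi(j\eps+i\eps\tau)),\qquad|\tau|<2 .$$
We drop $j$ while it is fixed. By assumption,
\begin{equation}\label{shift}
\psi_{m+1}(\tau)=\psi_m(\tau+1)\quad\mbox{for }|\tau|<1 .
\end{equation}
Let $\psi^\#=2|\psi'|/(1+|\psi|^2)$, and set
$$s_m=\psi_m^\#(0),\qquad \omega_m=\omega(\psi_m(0)),\qquad
e_m=s_m/\omega_m,\qquad N_m=2\,\partial\log\psi_m^\# .$$
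Then $|N_m|=|\nabla\log\psi_m^\#|$. Direct differentiation gives
\begin{equation}\label{ric}
\partial N_m=\tfrac12N_m^2+S\psi_m,\qquad
\bar\partial N_m=-\tfrac12(\psi_m^\#)^2 .
\end{equation}

\begin{lem}\label{slow}
Let $a>0$ be small enough and $\eps^2\le a$. If $\sum_{k<m}e_k^2\le a$, then
$\psi_m$ has no critical points and $|N_m|\le1/8$ for $|\tau|<2$.
\end{lem}

\begin{proof}
For $m=0$ we have $|N_0|\le C\eps$ and $|S\psi_0|\le C\eps^2$. Suppose that the
conclusion holds for all $k\le m$, and that $\sum_{k\le m}e_k^2\le a$.

Let $k\le m$. The ratio $\psi_k^\#/s_k$ lies between $1/2$ and $2$. So the
image of $\psi_k$ lies in $D(\psi_k(0),4\sqrt a\,\omega_k)$, and on this disk
$\omega/\omega_k$ lies between $1/2$ and $2$. By~(\ref{shift}),
$\|G'(\psi_k(0))\|=\psi_k^\#(1)/s_k$ also lies between $1/2$ and $2$. Hence
\begin{equation}\label{good}
\mbox{the conclusions of Lemma~\ref{univ} hold on }D(\psi_k(0),c_0\omega_k/2).
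\end{equation}
This disk contains the image of $\psi_k$. The chain rule gives, for $|\tau|<2$,
\begin{equation}\label{step}
|N_{k+1}-N_k|\le Ce_k,\qquad |S\psi_{k+1}-S\psi_k|\le Ce_k^2 .
\end{equation}

Summing the second inequality, we get $|S\psi_m|\le Ca$. Also
$(\psi_m^\#)^2\le Ca$. Let $\nu=\sup|N_m|\le1/8$. By~(\ref{ric}),
$|N_m(\tau)-N_m(0)|\le\nu^2+Ca$ for $|\tau|<2$. In particular,
$|N_m(0)|\ge\nu-\nu^2-Ca$. Integrating~(\ref{ric}) along $[0,1]$, we obtain
$$|N_m(1)-N_m(0)|\ge\tfrac12|N_m(0)|^2-\nu^3-Ca
\ge\tfrac12\nu^2-2\nu^3-Ca\ge\tfrac14\nu^2-Ca .$$
On the other hand, $N_m(1)=N_{m+1}(0)$ by~(\ref{shift}). So the left side is at
most $C\sqrt a$ by~(\ref{step}). Therefore $\nu\le Ca^{1/4}$, and
$|N_{m+1}|\le\nu+C\sqrt a\le1/8$ for small $a$.
\end{proof}

Let $m_j$ be the first $m$ for which $\sum_{k\le m}e_k^2>a$ in the tube $j$.
Put $m_j=\infty$ if there is no such $m$.

\begin{lem}\label{disj}
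If $a$ is small enough, the points $\psi_{j,k}(\tau)$ with $k\le m_j$ and
$|\tau|<1/4$ are different for different triples $(j,k,\tau)$.
\end{lem}

\begin{proof}
Let $z=\psi_{j,k}(\tau)$ with $1\le k\le m_j$, and let $w=\psi_{j,k-1}(\tau)$.
By~(\ref{shift}) both points lie in the image of $\psi_{j,k-1}$. So
\begin{equation}\label{short}
\dist(w,z)\le C\sqrt a\,\omega(z).
\end{equation}
By~(\ref{good}), $G$ is injective on $D(z,c_0\omega(z)/8)$. Thus $w$ is the only
preimage of $z$ in this disk, and it is determined by $z$.

Consequently, if two of our points coincide, we can lower both second indices
until one of them is zero. We arrive at
$\psi_{j,0}(\tau)=\psi_{j',k}(\tau')$. If $k=0$, the univalence of $\Phi$ gives
$j=j'$ and $\tau=\tau'$, so the original triples were equal.

Suppose that $k\ge1$. The Jordan curve $\Phi(\{\im\zeta=\eps/2\})$ divides the
sphere. Let $E$ be the side which contains the collar
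$\Phi(\{\eps/2<\im\zeta<b/2\})$. Then $\psi_{j,0}(\tau)\notin E$, while
$\psi_{j',1}(\tau')\in E$. The map $G$ sends the collar into $E$. The other
points of $E$ lie at a definite distance from $\partial E$, so they cannot leave
$E$ by a step which satisfies~(\ref{short}). By induction
$\psi_{j',k}(\tau')\in E$, a contradiction.
\end{proof}

\paragraph{Counting the tubes.}
Fix $a$ as in the two lemmas. For $k\le m_j$, Lemma~\ref{slow} and the Lipschitz
property of $\omega$ give
$$\int_{|\tau|<1/4}\frac{(\psi_k^\#)^2}{(\omega\circ\psi_k)^2}
\ge\frac{c\,s_k^2}{(\omega_k+s_k)^2}\ge c\min\{e_k^2,1\}.$$
If $m_j$ is finite, these integrals add up to at least $ca$. By
Lemma~\ref{disj} and~(\ref{area}), this happens for at most $Cn^2/a$ indices
$j$. For small $c_*$ there are more indices than that, so $m_j=\infty$ for some
$j$.

In this tube $s_m\le\pi e_m\to0$. Let $\Omega$ be the image of $\psi_0$. The
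diameters of $G^m(\Omega)$ tend to zero, so $\Omega$ lies in a Fatou component.
This component is invariant under $G$, because $\Omega$ meets $G(\Omega)$. It is
not a rotation domain, because the diameters tend to zero. Hence $\psi_m(0)$
converges to an attracting or parabolic fixed point of $G$. The modulus of its
multiplier is $\lim\|G'(\psi_m(0))\|\ge1/2$. \hfill$\square$

\section{Proof of Proposition~\ref{twist}}\label{ptwist}

Assume that the conclusion fails for infinitely many $k$. We pass to
subsequences without further notice. In these families every indifferent orbit
is persistent, since a non-constant multiplier of modulus one would take
irrationally indifferent values nearby. By~\cite{MSS}, the Julia set
$J(g_{k,t})$ moves holomorphically over $|t|<t_0$, and the motion commutes with
the dynamics. We call the motion of a single point a {\it trajectory}.

\paragraph{Limits of trajectories.}
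A repelling periodic point $a$ of $f$ gives trajectories $a_k(t)$ which converge
to $\phi_t(a)$. Two trajectories of the same family are equal or disjoint. Using
three points $a$, we see from Montel's theorem that the trajectories of all our
families form a normal family. Let $\cal T$ be the compact set of their limits
as $k\to\infty$.

By Hurwitz's theorem, every $z\in\cal T$ is equal to or disjoint from
$t\mapsto\phi_t(a)$. This holds first for repelling periodic points $a$, and
then, by their density, for all $a\in J(f)$. Therefore
\begin{equation}\label{stay}
z\in{\cal T},\ z(0)\in J(f)\quad\Longrightarrow\quad
z(t)\in J(f_t)\mbox{ for all }t .
\end{equation}

\paragraph{The Julia set enters the ring.}
Since $\im\sigma_k>0$, the functional equation extends $\Phi_{k,t}$ to a
meromorphic function on all of $\im\zeta>0$. Fix three repelling periodic points
$a$ of $f$. We claim that, for every $\eps>0$ and all large $k$, the function
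$\Phi_{k,0}$ takes one of the three values $a_k(0)$ in $0<\im\zeta<W+\eps$.

Otherwise Montel's theorem extends $\Psi$ meromorphically to this annulus, with
$f^{pn}\circ\Psi(\zeta)=\Psi(\zeta+n\alpha)$. The iterates of $f^p$ are then
normal on its image. This is impossible, since the image contains points of
$\partial A$.

So, for one of these points $a$, there are integers $N_k\ge0$ and points
$\zeta_k$ with $0\le\im\zeta_k<\im\sigma_k$ such that
$$\Phi_{k,0}(\zeta_k+N_k\sigma_k)=a_k(0),\qquad
\im(\zeta_k+N_k\sigma_k)\to W .$$
The limit cannot be less than $W$, because $a\notin A$. The point
$\Phi_{k,0}(\zeta_k)$ is a preimage of $a_k(0)$, so it lies in the Julia set.
Let $z_k$ be its trajectory.

\paragraph{It follows the upper boundary.}
By normality there is $t_1\in(0,t_0)$ such that, for $|t|<t_1$ and large $k$,
$$z_k(t)=\Phi_{k,t}(\zeta_k+\theta_k(t)),\qquad
\theta_k(0)=0,\qquad|\theta_k(t)|<W/4,$$
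with $\theta_k$ holomorphic. Let $\theta_k\to\theta$. Applying $g_{k,t}^{pN_k}$,
we get
$$\Phi_{k,t}(\zeta_k+N_k\sigma_k+\theta_k(t))=a_k(t)\to\phi_t(a).$$
The point $\phi_t(a)$ is not in the ring $\phi_t(A)$. Hence
$W+\im\theta(t)\ge W(t)$, that is, $\im(\theta(t)-tW)\ge0$. Equality holds at
$t=0$, so
$$\theta(t)=tW .$$

\paragraph{It cannot follow the lower boundary.}
Fix $0<s<1$, and choose integers $M_k$ with $M_k\im\sigma_k\to sW$. We may assume
that $\zeta_k-M_k\sigma_k\to x_s-isW$ in $\C/\Z$, with $x_s$ real.

Let $t$ run over the segment $I=[0,it_1/2]$. For $0\le m\le M_k$, the imaginary
part of $\zeta_k+\theta_k(t)-m\sigma_k$ lies between $(\im t-s)W-o(1)$ and
$W\im t+o(1)$. So these points stay a definite distance inside $\Pi_{W(t)}$,
where $\Phi_{k,t}$ is univalent. Thus
$$\Phi_{k,t}(\zeta_k+\theta_k(t)-M_k\sigma_k),\qquad t\in I,$$
is a continuous preimage of $z_k(t)$ under $g_{k,t}^{pM_k}$, and is never a
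critical point of this map. The trajectory which starts at the same point is
another continuous preimage, so the two agree on $I$. In the limit we obtain
$z^s\in\cal T$ with
$$z^s(t)=\Psi_t(x_s-isW+tW),\qquad t\in I .$$

Finally let $s\to1$, so that $z^s\to z\in\cal T$ and $x_s\to x$. Then
$z(0)\in\partial A\subset J(f)$. But for $t=it_1/2$ the point
$$z(t)=\Psi_t\big(x-i(1-t_1/2)W\big)$$
lies inside the ring $\phi_t(A)$. This contradicts~(\ref{stay}), and completes
the proofs of Proposition~\ref{twist} and Theorem~\ref{main}. \hfill$\square$

\end{document}
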